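\documentclass[11pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\I}{\mathcal I}
\newcommand{\sP}{\mathsf P}
\newcommand{\sR}{\mathsf R}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\ch}{\operatorname{char}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\height}{\operatorname{ht}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
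\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}{Problem}
\newtheorem{question}{Question}
\newtheorem{note}{Note}
\numberwithin{equation}{section}
\begin{document}

\title[Characters of simple highest weight modules]{Characters of simple highest weight modules over Borcherds--Kac--Moody Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be a symmetrizable Borcherds--Kac--Moody Lie algebra of finite rank, and let $L(\lambda)$ be its simple module of highest weight $\lambda\in\h^*$. We give an explicit recursion of Kazhdan--Lusztig type for the character and the $\n^-$-homology of $L(\lambda)$. It covers: 1) every $\lambda$ in the cone $P^{\pm}$ of Pal and Teja, over every such $\g$; 2) every $\lambda\in\h^*$, if the Dynkin diagram has no affine subdiagram. For arbitrary $\g$ and $\lambda$, it reduces the problem to affine Lie algebras at the critical level, a case which we do not solve.

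When all simple roots are imaginary and pairwise non-orthogonal, we solve the recursion in closed form. The Kac--Kazhdan lower bound for the number of maximal vectors is then always attained, and it also equals the composition multiplicity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All Lie algebras are over $\CC$, and $\NN=\{1,2,\ldots\}$. Let $\g=\g(A)=\n^-\oplus\h\oplus\n^+$ be the Borcherds--Kac--Moody (BKM) Lie algebra of a symmetrizable BKM-Cartan matrix $A$, indexed by a finite set $\I$; see \cite{Bo} and \cite[\S11.13]{Kac}. The nodes with $A_{ii}=2$, $A_{ii}=0$ and $A_{ii}<0$ form the sets $\I^+$, $\I^0$ and $\I^-$. We write $\alpha_i$, $\alpha_i^\vee$ and $e_i,f_i$ for the simple roots, simple coroots and Chevalley generators. The invariant form is normalized by $(\lambda,\alpha_i)=d_i\lambda(\alpha_i^\vee)$ with $d_i>0$, and $\rho$ satisfies $2(\rho,\alpha_i)=(\alpha_i,\alpha_i)$. Let $M(\lambda)\twoheadrightarrow L(\lambda)$ be the Verma module and its simple quotient. A weight vector killed by $\n^+$ is called \emph{maximal}.

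Pal and Teja \cite[Theorem A]{PT} found the set of weights of every $L(\lambda)$, and they report an extension to all highest weight modules. The multiplicities of these weights remained open. Their work singles out the cone
\[
P^{\pm}=\big\{\lambda\in\h^*\ \big|\ \lambda(\alpha_i^\vee)\in\tfrac{A_{ii}}2\ZZ_{\ge0}\text{ for all }i\in\I\big\}.
\]
It contains $\rho$, and in general it is not contained in the dominant integral cone $P^+$, where the Weyl--Kac--Borcherds formula holds.

\begin{problem}[{cf. \cite[Question 3]{PT}}]\label{Pb1}
Find $\ch L(\lambda)$ for $\lambda\in P^\pm$, and more generally for $\lambda\in\h^*$. What takes the place of the Weyl group and its length function?
\end{problem}

\begin{problem}[{\cite[Questions 2 and 4]{PST}}]\label{Pb2}
Kac and Kazhdan \cite{KK} bound from below the number of independent maximal vectors of a given weight in $M(\lambda)$. Is the bound exact when $A$ has negative entries?
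\end{problem}

The closest earlier results are the following. Theorem C of \cite{PT} treats $\lambda\in P^\pm$ for certain $2\times2$ matrices with negative entries, when $\lambda=\rho$ or when $\alpha_1+\alpha_2$ or $2\alpha_1+2\alpha_2$ solves the norm equality \eqref{norm} below. Theorem D of \cite{PT} treats $\lambda=\rho$ in negative type $A_n$. Pal, Sarkar and Teja \cite{PST} continue in rank 2. They settle Problem \ref{Pb2} in the degrees $(2,n)$, $(n,2)$ and $(3,3)$. For a family with one interior solution of the norm equality, they find the characters up to one unknown integer.

Kazhdan--Lusztig theory for Kac--Moody algebras (see \cite{KT,Fi}) deals with blocks in which no imaginary root solves the Kac--Kazhdan equation. Naito \cite{Na} extended it to the weights that occur in the Weyl--Kac--Borcherds numerators. In Problem \ref{Pb1}, arbitrary imaginary roots can solve that equation, and such solutions can form chains.

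We solve Problem \ref{Pb1} on all of $P^\pm$, in every rank and with all three types of nodes. We solve it on all of $\h^*$ when there is no affine subdiagram (Theorems \ref{ThmA} and \ref{ThmB}). Theorem \ref{ThmC} answers Problem \ref{Pb2} positively, in every rank and degree.

\begin{note}
We fall short of a formula for all $\g$ and all $\lambda$. The missing input is one family of polynomials attached to affine Lie algebras at the critical level; see Question \ref{Qcrit}. Also, symmetrizability is essential to our method, whereas the weight-set formula of \cite{PT} does not need it.
\end{note}

\section{Ingredients: linkage, tame weights and two matrices}

Put $Q^+=\sum_i\ZZ_{\ge0}\alpha_i$. We write $\mu\preceq\lambda$ if $\lambda-\mu\in Q^+$, and $\prec$ for the strict order. Let $\Delta^+$ be the set of positive roots. The Weyl group $W$ is generated by the $s_i$, $i\in\I^+$, and $w\bullet\lambda=w(\lambda+\rho)-\rho$. For $\gamma\in Q^+$ put
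\begin{equation}\label{norm}
q_\lambda(\gamma)=(\lambda+\rho,\gamma)-\tfrac12(\gamma,\gamma).
\qquad\text{The \emph{norm equality} is }\ q_\lambda(\gamma)=0.
\end{equation}
It says that $\lambda+\rho$ and $\lambda-\gamma+\rho$ have the same norm. Note that $q_{\lambda-\beta}(\gamma-\beta)=q_\lambda(\gamma)-q_\lambda(\beta)$. For $\gamma\ne0$, the Kac--Kazhdan bound of Problem \ref{Pb2} is
\[
N(\gamma)=\sum_{d\in\NN}\dim\g_{\gamma/d}.
\]

\begin{definition}
(a) A \emph{step} is a move $\nu\mapsto\nu-k\beta$ with $\beta\in\Delta^+$, $k\in\NN$ and $q_\nu(k\beta)=0$. It is \emph{imaginary} if $(\beta,\beta)\le0$. We write $\mu\uparrow\lambda$ if zero or more steps lead from $\lambda$ to $\mu$.

(b) For a connected $J\subseteq\I^+$ of affine type, let $\delta_J$ be the least positive imaginary root supported on $J$. A weight $\nu$ is \emph{critical} if $(\nu+\rho,w\delta_J)=0$ for some such $J$ and some $w\in W$.

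(c) A weight $\lambda$ is \emph{tame} if no sequence of zero or more imaginary steps leads from $\lambda$ to a critical weight.

(d) A nonzero $\gamma\in Q^+$ is \emph{fundamental} if $\supp\gamma$ is connected and $(\gamma,\alpha_i)\le0$ for all $i\in\I^+$. The same inequality holds automatically for $i\notin\I^+$.
\end{definition}

\begin{observation}\label{Obs tame}
The set of tame weights is stable under the dot action of $W$, since $W$ permutes the critical weights and the positive imaginary roots. It is stable under imaginary steps by definition. Any other step is a dot reflection. So if $\lambda$ is tame and $\mu\uparrow\lambda$, then $\mu$ is tame.
\end{observation}

We use matrices $\mathsf X=(\mathsf X_{\mu,\lambda})_{\mu,\lambda\in\h^*}$ over $\ZZ[v,v^{-1}]$ with $\mathsf X_{\mu,\lambda}=0$ unless $\mu\preceq\lambda$. Their products involve only finite sums. A bar denotes the substitution $v\mapsto v^{-1}$, and $[F]_+$ is the part of $F$ with strictly positive powers of $v$. We put
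\[
z=v-v^{-1}.
\]

\begin{definition}
Let
\[
\sP_{\mu,\lambda}=\sum_{k\ge0}(-v)^k\dim H_k\big(\n^-,L(\lambda)\big)_\mu,
\qquad\qquad \sR=\overline{\sP}\,\sP^{-1}.
\]
\end{definition}

Both matrices have $1$ on the diagonal, and $\sR\overline{\sR}=1$. For $\mu\prec\lambda$ we have $\sP_{\mu,\lambda}\in v\ZZ[v]$, because $L(\lambda)$ is generated over $\n^-$ by its top. Thus $\overline\sP=\sR\sP$ recovers $\sP$ from $\sR$:
\begin{equation}\label{PfromR}
\sP_{\mu,\lambda}=-\Big[\sum_{\mu\prec\nu\preceq\lambda}\sR_{\mu,\nu}\,\sP_{\nu,\lambda}\Big]_+\qquad(\mu\prec\lambda).
\end{equation}
The Euler--Poincar\'e principle then gives
\begin{equation}\label{char}
\ch L(\lambda)=\sum_{\mu\preceq\lambda}\sP_{\mu,\lambda}(1)\ch M(\mu)
=\frac{\sum_{\mu\preceq\lambda}\sP_{\mu,\lambda}(1)\,e^\mu}{\prod_{\alpha\in\Delta^+}(1-e^{-\alpha})^{\dim\g_\alpha}}.
\end{equation}
So far everything is formal. Our task is to compute $\sR$ without knowing the simple modules.

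\section{Main results}

\subsection{Characters of simple modules over symmetrizable $\g$}

\begin{thmx}\label{ThmA}
Let $\lambda\in\h^*$ be arbitrary, and let $\mu=\lambda-\gamma\prec\lambda$.
\begin{itemize}
\item[(R0)] $\sR_{\mu,\lambda}=\sP_{\mu,\lambda}=0$ unless $\mu\uparrow\lambda$. In particular, both vanish if $q_\lambda(\gamma)\ne0$.
\item[(R1)] If $\gamma=\gamma'+\gamma''$, where $\gamma',\gamma''\in Q^+$ have disjoint supports with no edge between them, then $\sR_{\mu,\lambda}=\sR_{\lambda-\gamma',\lambda}\,\sR_{\lambda-\gamma'',\lambda}$.
\item[(R2)] Suppose $(\gamma,\alpha_i)>0$ for some $i\in\I^+$. Put $s=s_i$, $l=(\lambda+\rho)(\alpha_i^\vee)$ and $m=(\mu+\rho)(\alpha_i^\vee)$, so that $l-m\in\NN$. Then
\[
\sR_{\mu,\lambda}=\begin{cases}
\sR_{s\bullet\mu,\,s\bullet\lambda}&\text{if $l\notin\ZZ$, or if $l\in\ZZ$ and $lm>0$},\\
v\,\sR_{s\bullet\mu,\,s\bullet\lambda}&\text{if }lm=0,\\
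\sR_{s\bullet\mu,\,s\bullet\lambda}+z\,\sR_{s\bullet\mu,\,\lambda}&\text{if $l\in\ZZ$ and $l>0>m$}.
\end{cases}
\]
\item[(R3)] Suppose $\gamma$ is fundamental, is not a multiple of any $\delta_J$, and satisfies $q_\lambda(\gamma)=0$. Then $\sR_{\mu,\lambda}=zE$, where $E\in\ZZ_{\ge0}[v]$ and $E(1)=N(\gamma)$. Explicitly,
\[
E=N(\gamma)+Z(v)-Z(1),\qquad\text{where}\quad
Z=\Big[-z^{-1}\sum_{\mu\prec\nu\prec\lambda}\sR_{\mu,\nu}\,\overline{\sR}_{\nu,\lambda}\Big]_+.
\]
\end{itemize}
\end{thmx}

Rule (R2) has the form of the usual recursion for Kazhdan--Lusztig $R$-polynomials. It holds whether or not $\mu\in W\bullet\lambda$. Rule (R3) takes over when no reflection lowers $\gamma$.

\begin{thmx}\label{ThmB}
If $\lambda$ is tame, then \textup{(R0)--(R3)} and \eqref{PfromR} compute each $\sP_{\mu,\lambda}$ in finitely many steps from $A$, $\lambda$ and the root multiplicities of $\g$. They therefore give every $\dim H_k(\n^-,L(\lambda))_\mu$, and they give $\ch L(\lambda)$ by \eqref{char}. The following weights are tame:
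\begin{itemize}
\item[(a)] every $\lambda\in\h^*$, if no subset of $\I^+$ is of affine type;
\item[(b)] every $\lambda$ with $(\lambda+\rho,w\delta_J)\notin\RR_{\le0}$ for all $w$ and $J$;
\item[(c)] every $\lambda$ with $\lambda(\alpha_i^\vee)\in\RR_{\ge0}$ for all $i\in\I^+$, and so every $\lambda\in P^\pm\cup P^+$.
\end{itemize}
For an arbitrary $\lambda$, the same rules compute $\sP_{\mu,\lambda}$ once the polynomials $\sR_{\nu-k\delta_J,\nu}$ with $(\nu+\rho,\delta_J)=0$ are given. These depend only on the affine algebra $\g(A_{J\times J})$ and the numbers $\nu(\alpha_j^\vee)$, $j\in J$.
\end{thmx}

The root multiplicities are known from the denominator identity. In the terms of Problem \ref{Pb1}, the Weyl orbit is replaced by $\{\mu\mid\mu\uparrow\lambda\}$, and the length by the exponent of $v$.

\begin{cor}
If $\I^+=\emptyset$, then for every $\lambda\in\h^*$ the series $e^{-\lambda}\ch L(\lambda)$ depends only on the unlabelled edges of the Dynkin graph and on the set $\{\gamma\in Q^+\mid q_\lambda(\gamma)=0\}$.
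\end{cor}

Indeed, $\n^-$ then depends only on the graph. The norm test in (R0), together with (R1) and (R3), uses no further data.

\begin{example}
Let $\I=\{0,1,2,3\}$, with $A_{ii}=-2$, with $A_{0j}=A_{j0}=-1$ for $j>0$, and with all other entries $0$. Let $\lambda\in P^\pm$ have the values $0,-1,-1,-1$ on the simple coroots. The nonzero solutions $\gamma\preceq\sum_i\alpha_i$ of \eqref{norm} are $\gamma_S=\alpha_0+\sum_{j\in S}\alpha_j$, for $S\subseteq\{1,2,3\}$. Each has $N(\gamma_S)=1$. The rules give
\[
\sR_{\lambda-\gamma_S,\lambda-\gamma_{S'}}=z^{|S\setminus S'|}\quad(S'\subseteq S),
\qquad\quad \sR_{\lambda-\gamma_S,\lambda}=zv^{|S|}.
\]
Hence $\sP_{\lambda-\gamma_S,\lambda}=-v,\ 0,\ -v,\ v^2$ for $|S|=0,1,2,3$. So a solution with connected support can enter the numerator with either sign, or not at all.
\end{example}

Here is a guess for the missing rule. We have no proof of it, and we do not use it.

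\begin{question}\label{Qcrit}
Let $\g$ be affine and $(\lambda+\rho,\delta)=0$. Are there integers $a_{kj}\ge0$ such that
\[
\sum_{k\ge0}\sR_{\lambda-k\delta,\lambda}\,x^k=\prod_{k\ge1}\ \prod_{j=1}^{\dim\g_{k\delta}}\frac{1-v^{a_{kj}-1}x^k}{1-v^{a_{kj}+1}x^k}\ ?
\]
If so, $\sR\overline\sR=1$ would determine them as in (R3), and Theorem \ref{ThmB} would extend to all weights.
\end{question}

\subsection{A closed formula when $\n^-$ is free}
Suppose that $A_{ii}\le0$ for all $i$ and $A_{ij}<0$ for all $i\ne j$. This includes all the negative rank-2 matrices of \cite{PT,PST}. Then $\n^-$ is the free Lie algebra on the $f_i$ \cite[\S11.13]{Kac}. By Witt's formula, $N(\gamma)$ counts the necklaces with $\gamma_i$ beads of colour $i$, where $\gamma=\sum_i\gamma_i\alpha_i$:
\[
N(\gamma)=\frac1{\height\gamma}\sum_{d\mid\gcd(\gamma_i)}\phi(d)\,\frac{(\height\gamma/d)!}{\prod_i(\gamma_i/d)!}\qquad(\phi\text{ is Euler's function}).
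\]

\begin{thmx}\label{ThmC}
Let $A$ be as above, of any rank, and let $\lambda\in\h^*$.
\begin{itemize}
\item[(a)] If $0\ne\gamma\in Q^+$ and $q_\lambda(\gamma)=0$, then
\[
\dim\operatorname{Hom}_\g\big(M(\lambda-\gamma),M(\lambda)\big)=[M(\lambda):L(\lambda-\gamma)]=N(\gamma).
\]
If $q_\lambda(\gamma)\neq0$, then the first two numbers vanish.
\item[(b)] Summing over all chains $0=\gamma^0\prec\gamma^1\prec\cdots\prec\gamma^k$ $(k\ge0)$ of solutions of \eqref{norm}, we have
\[
\ch L(\lambda)=\frac{\sum(-1)^k\,N(\gamma^1-\gamma^0)\cdots N(\gamma^k-\gamma^{k-1})\ e^{\lambda-\gamma^k}}{1-\sum_{i\in\I}e^{-\alpha_i}}.
\]
\item[(c)] Every submodule of $M(\lambda)$ is generated by maximal vectors. Every quotient $V$ of $M(\lambda)$ satisfies $\ch V=\sum_\mu\dim(V^{\n^+})_\mu\,\ch L(\mu)$.
\end{itemize}
\end{thmx}

In particular, the integer $r$ left open in \cite[Theorem B]{PST} is $N(M_1\alpha_1+n\alpha_2)$, in the notation used there.

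\begin{example}
Let $A=\left(\begin{smallmatrix}-4&-1\\-1&-4\end{smallmatrix}\right)$, $\lambda(\alpha_1^\vee)=-6$ and $\lambda(\alpha_2^\vee)=0$. The nonzero solutions of \eqref{norm} are $(4,0)$, $(0,1)$, $(1,2)$ and $(2,2)$. By (b), the coefficient at $(1,2)$ is $-1+1=0$, and the one at $(2,2)$ is $-2+1+1-1=-1$. So the numerator is
\[
e^\lambda-e^{\lambda-4\alpha_1}-e^{\lambda-\alpha_2}-e^{\lambda-2\alpha_1-2\alpha_2}.
\]
This corrects \cite[Theorem C(III), Case (C)]{PT}, where the last term is absent. That term is also forced by \cite[Proposition 3.7]{PT}: the maximal vectors of degree $(2,2)$ span a plane, and only a line in it lies in the submodule $M(\lambda-\alpha_2)$.
\end{example}

\subsection{Organization of the paper}
1) Section \ref{S4} contains the algebraic lemmas. They adapt standard arguments, and we include the proofs.

2) Section \ref{S5} realizes $\sR$ in the cohomology of configuration spaces of $\CC^\times$. It rests on the theorems of Schechtman--Varchenko \cite{SV} and Khoroshkin--Varchenko \cite{KV}, and on the factorization property familiar from \cite{BFS}. The use of purity and duality goes back to Kazhdan--Lusztig \cite{KL}. Sawin \cite{Saw} applied it to such sheaves in the study of multiple Dirichlet series, and Sawin--Whitehead \cite{SW} proved functional equations for those series.

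3) Section \ref{S6} contains the two main steps. We deduce (R2) from the inversion $t\mapsto1/t$ of $\CC^\times$. We deduce (R3) from a vanishing theorem on a torus. It resembles generic vanishing \cite{GL}, but it holds for every $\lambda$.

4) Section \ref{S7} proves Theorem \ref{ThmC}.

\section{Preliminaries on the homology of simple modules}\label{S4}

\subsection{Linkage and disconnected supports}
We use two facts from \cite[Theorems 1 and 2]{KK}. First, if $L(\mu)$ is a subquotient of $M(\lambda)$, then $\mu\uparrow\lambda$. Second, up to a nonzero constant, the determinant of the Shapovalov form on $M(\lambda)_{\lambda-\gamma}$ is
\begin{equation}\label{det}
\prod_{\beta\in\Delta^+}\prod_{k\in\NN}q_\lambda(k\beta)^{\,\dim\g_\beta\,\cdot\,\dim U(\n^-)_{k\beta-\gamma}}.
\end{equation}

\begin{lemma}\label{L01}
Rules \textup{(R0)} and \textup{(R1)} hold. Moreover, if $\supp\gamma\subseteq J$, then $\sP_{\lambda-\gamma,\lambda}$ and $\sR_{\lambda-\gamma,\lambda}$ depend only on $\gamma$, $A_{J\times J}$ and the numbers $\lambda(\alpha_j^\vee)$, $j\in J$.
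\end{lemma}

\begin{proof}
Since $\uparrow$ is transitive, it suffices to prove (R0) for $\sP$. Let $\mu\prec\lambda$ with $\sP_{\mu,\lambda}\ne0$, and let $K$ be the maximal submodule of $M(\lambda)$. As $M(\lambda)$ is $U(\n^-)$-free, $H_*(\n^-,K)_\mu\ne0$. By \cite[Lemma 9.6]{Kac}, $K$ has a finite filtration in which each quotient either is some $L(\nu)$ with $\mu\preceq\nu\prec\lambda$, or has no weight $\succeq\mu$. Quotients of the second kind have no homology of weight $\mu$. So $\sP_{\mu,\nu}\ne0$ for one such $\nu$. Then $\nu\uparrow\lambda$, and $\mu\uparrow\nu$ by induction on $\height(\lambda-\mu)$.

The sum of the spaces $L(\lambda)_{\lambda-\beta}$ with $\supp\beta\subseteq J$ is the simple highest weight module of the subalgebra generated by $\h$ and the $e_j,f_j$, $j\in J$. This gives the last assertion. If $J=J'\sqcup J''$ with no edge between the parts, then this module is the tensor product of the modules for $J'$ and $J''$. By the K\"unneth formula, the restriction of $\sP$ to the weights $\lambda-\beta$ is the tensor product of the two corresponding matrices. The same then holds for $\sR$, which gives (R1).
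\end{proof}

\subsection{Real simple reflections}
Fix $i\in\I^+$, and put $s=s_i$, $f=f_i$ and $\fl=\CC e_i\oplus\h\oplus\CC f$. Let $\fu^\pm\subset\n^\pm$ be the sum of the root spaces other than $\g_{\pm\alpha_i}$. Grade by the total coefficient of the $\alpha_j$ with $j\neq i$. Then each graded piece of $\fu^\pm$ is a finite-dimensional $\fl$-module, and $\fu^+$ is generated by its first piece $\fu_1^+$. Let $\Lambda_+$ and $\Lambda_0$ be the sets of weights $\nu$ with $(\nu+\rho)(\alpha_i^\vee)\in\NN$ and $(\nu+\rho)(\alpha_i^\vee)=0$, respectively.

\begin{lemma}\label{Lint}
Let $\lambda\in\Lambda_+$. Then $\sP_{s\bullet\mu,\lambda}=-v\,\sP_{\mu,\lambda}$ for $\mu\in\Lambda_+$, and $\sP_{\mu,\lambda}=0$ for $\mu\in\Lambda_0$.
\end{lemma}

\begin{proof}
The module $L=L(\lambda)$ is $\fl$-integrable. So $H_k(\fu^-,L)$ is a direct sum of finite-dimensional simple $\fl$-modules. A summand of highest weight $\mu\in\Lambda_+$ has one-dimensional $\CC f$-homology in degrees $0$ and $1$, of weights $\mu$ and $s\bullet\mu$. Now apply the Hochschild--Serre sequence
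\begin{equation}\label{HS}
0\to H_0\big(\CC f,H_k(\fu^-,L)\big)\to H_k(\n^-,L)\to H_1\big(\CC f,H_{k-1}(\fu^-,L)\big)\to0.
\end{equation}
\end{proof}

The next proof uses Arkhipov's twisting functor, in the form of localization at $f$ (cf. \cite{Ma}).

\begin{lemma}\label{Lnonint}
If $\lambda(\alpha_i^\vee)\notin\ZZ$, then $\sP_{s\bullet\mu,s\bullet\lambda}=\sP_{\mu,\lambda}$ and $\sR_{s\bullet\mu,s\bullet\lambda}=\sR_{\mu,\lambda}$ for all $\mu$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the category of weight $\fl$-modules on which $e_i$ is locally nilpotent and $\alpha_i^\vee$ has no integer eigenvalue. Its objects are direct sums of simple Verma modules $M_\fl(\mu)$. The functor $\mathcal TV=V[f^{-1}]/V$ is exact on $\mathcal C$. It takes $M_\fl(\mu)$ to the simple module of lowest weight $\mu+\alpha_i$.

Let $F$ be an integrable $\fl$-module and $V\in\mathcal C$. Then $f$ acts invertibly on $F\otimes V[f^{-1}]$ and locally nilpotently on $F\otimes\mathcal TV$. Hence $(F\otimes V)[f^{-1}]=F\otimes V[f^{-1}]$ and $\mathcal T(F\otimes V)=F\otimes\mathcal TV$.

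Take $V=L(\lambda)$. As $\operatorname{ad}f$ is locally nilpotent on $U(\g)$, both $V[f^{-1}]$ and $\mathcal TV$ are $\g$-modules. Apply the previous paragraph to the complex $\bigwedge^\bullet\fu^-\otimes V$ and to the action map $V\to(\fu_1^+)^*\otimes V$. Since $\fl$-maps extend uniquely to localizations, we get
\[
H_k(\fu^-,\mathcal TV)=\mathcal TH_k(\fu^-,V),\qquad(\mathcal TV)^{\fu^+}=\mathcal T(V^{\fu^+}).
\]
Let $V'$ be the twist of $\mathcal TV$ by the standard automorphism of $\g$ lifting $s$. This automorphism preserves $\fu^\pm$, and it turns $\mathcal TM_\fl(\mu)$ into $M_\fl(s\bullet\mu)$. Therefore $H_0(\fu^-,V')$ and $(V')^{\fu^+}$ both reduce to the top graded piece $M_\fl(s\bullet\lambda)$ of $V'$. The first fact makes $V'$ a highest weight module, and the second makes it simple. So $V'=L(s\bullet\lambda)$.

Objects of $\mathcal C$ are $\CC[f]$-free. By \eqref{HS}, $\dim H_k(\n^-,V)_\mu$ is thus the multiplicity of $M_\fl(\mu)$ in $H_k(\fu^-,V)$, and likewise for $V'$. This proves the claim for $\sP$. The claim for $\sR=\overline\sP\sP^{-1}$ follows.
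\end{proof}

\subsection{Fundamental degrees}
The identity in the next proof is the one used by Kac \cite{Kac80} for the fundamental region of a quiver.

\begin{lemma}\label{Lconvex}
Let $\gamma$ be fundamental. Then either $\gamma\in\NN\alpha_i$ with $i\in\I^0$, or $\gamma\in\NN\delta_J$ for some $J$, or
\begin{equation}\label{convex}
(\beta,\gamma-\beta)<0\qquad\text{for all }\ 0\prec\beta\prec\gamma.
\end{equation}
\end{lemma}

\begin{proof}
Write $\gamma=\sum_{i\in J}\gamma_i\alpha_i$ with $J=\supp\gamma$, and $\beta=\sum_{i\in J} x_i\gamma_i\alpha_i$ with $0\le x_i\le1$. Then
\[
(\beta,\gamma-\beta)=\sum_ix_i(1-x_i)\gamma_i(\alpha_i,\gamma)+\sum_{i<j}(x_i-x_j)^2\gamma_i\gamma_j(\alpha_i,\alpha_j).
\]
No term is positive. Suppose the sum vanishes for some $0\prec\beta\prec\gamma$. Since $J$ is connected, all $x_i$ are equal, and they lie in $(0,1)$. Hence $(\alpha_i,\gamma)=0$ for all $i\in J$. If some $i\in J$ is not in $\I^+$, this forces $J=\{i\}\subseteq\I^0$. Otherwise $J$ is affine and $\gamma\in\NN\delta_J$, by \cite[Theorem 4.3]{Kac}.
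\end{proof}

Call $\lambda$ \emph{$\gamma$-generic} if $q_\lambda(\gamma)=0$ and $q_\lambda(\beta)\ne0$ for all $0\prec\beta\prec\gamma$. Part (b) below is essentially \cite[Proposition 4.1]{KK}.

\begin{lemma}\label{Lgeneric}
\textup{(a)} If $\gamma\neq0$ satisfies \eqref{convex}, then the $\gamma$-generic weights are dense in the hyperplane $\{\lambda\mid q_\lambda(\gamma)=0\}$.

\textup{(b)} If $\lambda$ is $\gamma$-generic, then the kernel of $M(\lambda)_{\lambda-\gamma}\to L(\lambda)_{\lambda-\gamma}$ consists of maximal vectors and has dimension $N(\gamma)$.
\end{lemma}

\begin{proof}
(a) We have $q_\lambda(\beta)=(\lambda+\rho-\frac12\gamma,\beta)+\frac12(\beta,\gamma-\beta)$. On the hyperplane, this is a nonconstant affine function of $\lambda$ if $\beta\notin\QQ\gamma$. Otherwise it is the nonzero constant $\frac12(\beta,\gamma-\beta)$.

(b) Choose $\xi$ with $(\xi,\gamma)=1$, and let $M$ be the Verma module of highest weight $\lambda+t\xi$ over $\CC[[t]]$. By \eqref{det}, the Shapovalov form is unimodular in each degree $\beta\prec\gamma$. So the kernel in question consists of maximal vectors. In degree $\gamma$, the determinant vanishes to order $N(\gamma)$. It remains to show that no elementary divisor is divisible by $t^2$.

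Let $x\in M$ have degree $\gamma$, with $\langle x,M\rangle\subseteq t^2\CC[[t]]$. By contravariance and unimodularity, $\n^+x\subseteq t^2M$. Let $(e^{(j)})$ and $(f^{(j)})$ be dual bases of root vectors in $\n^+$ and $\n^-$. The Casimir operator gives
\[
tx=q_{\lambda+t\xi}(\gamma)\,x=\sum\nolimits_jf^{(j)}e^{(j)}x\in t^2M.
\]
So $x\in tM$, as required.
\end{proof}

\section{The matrix $\sR$ and configurations of points on $\CC^\times$}\label{S5}

\subsection{Notation}
Let $\gamma=\sum_i\gamma_i\alpha_i\in Q^+$ have height $n$. Let $X_\gamma\cong\CC^n$ be the space of tuples $y=(y_i)_{i\in\I}$ of monic polynomials with $\deg y_i=\gamma_i$. We view the roots of $y_i$ as points of colour $i$. The tuple with all roots zero is denoted by $0$. Let $X_\gamma^\times$ be the open set where all roots are nonzero, and $X_\gamma^\circ$ the one where they are also distinct.

Let $\Gamma\subset\CC$ be a $\QQ$-subspace containing all $(\alpha_i,\alpha_j)$ and $(\lambda,\alpha_i)$, and let $\varphi:\Gamma\to\CC$ be $\QQ$-linear. Put $B_{ij}=\varphi((\alpha_i,\alpha_j))$ and $c_i=\varphi((\lambda,\alpha_i))$. The branches of
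\begin{equation}\label{master}
\Phi_{\lambda,\gamma}=\prod_i\operatorname{disc}(y_i)^{(1+B_{ii})/2}\ \prod_{i<j}\operatorname{Res}(y_i,y_j)^{B_{ij}}\ \prod_iy_i(0)^{-c_i}
\end{equation}
span a rank one local system $\mathcal L$ on $X_\gamma^\circ$. Let $\IC^\varphi_{\lambda,\gamma}$ be the intermediate extension of $\mathcal L[n]$ to $X_\gamma$. Scaling the roots preserves the natural stratification and contracts $X_\gamma$ to $0$. So restriction to the stalk is an isomorphism:
\begin{equation}\label{cone}
H^k(X_\gamma,\IC^\varphi_{\lambda,\gamma})\ \cong\ \mathcal H^k(\IC^\varphi_{\lambda,\gamma})_0.
\end{equation}

\begin{theorem}[{\cite[\S6]{SV}, \cite[\S6]{KV}}]\label{SVKV}
Fix $\lambda\in\h^*$ and $\gamma\in Q^+$. If $\varphi$ is multiplication by a sufficiently small $\varepsilon\ne0$, then for all $k$,
\[
H^{-k}(X_\gamma,\IC^\varphi_{\lambda,\gamma})\ \cong\ H_k\big(\n^-,L(\lambda)\big)_{\lambda-\gamma}.
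\]
\end{theorem}

We recall how the two sources combine, since the generality matters. Schechtman and Varchenko allow any symmetric matrix $((\alpha_i,\alpha_j))$ and any $\lambda$. They consider the chain complex of the free Lie algebra on the $f_i$ with coefficients in its Verma module. They identify its part of degree $\gamma$ with the skew-invariant flag complex of the arrangement $\{t_a=0\},\{t_a=t_b\}$ in $\CC^n$, compatibly with the contravariant forms. Dividing by the kernels of these forms gives $C_\bullet(\n^-,L(\lambda))_{\lambda-\gamma}$ on one side, and the skew-invariant complex of flag forms on the other. Khoroshkin and Varchenko prove that the complex of flag forms of a central arrangement with small exponents computes its intersection cohomology, equivariantly for finite symmetry groups. The factors $\operatorname{disc}(y_i)^{1/2}$ in \eqref{master} account for skew-invariance.

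\subsection{Passing to finite monodromy}
The exponents above need not be rational or even real. The following lemma lets us use weight filtrations nevertheless. Its first step is a simple case of the constructibility results of \cite{BW}.

\begin{lemma}\label{Lrational}
Fix finitely many pairs $(\nu,\beta)\in\h^*\times Q^+$. Let $\Gamma$ be the $\QQ$-span of all the $(\alpha_i,\alpha_j)$ and $(\nu,\alpha_i)$. There is a $\QQ$-linear map $\varphi:\Gamma\to\QQ$, as close to the real part map as we wish, such that for all large $\kappa\in\NN$, all these pairs and all $k$,
\[
\dim\mathcal H^{-k}(\IC^{\varphi/\kappa}_{\nu,\beta})_0=\dim H_k\big(\n^-,L(\nu)\big)_{\nu-\beta}.
\]
\end{lemma}

\begin{proof}
Choose a basis $g_1,\ldots,g_d$ of $\Gamma$ whose $\ZZ$-span contains all $\frac12(\alpha_i,\alpha_j)$ and $(\nu,\alpha_i)$. The local systems depend on $\varphi$ only through the point $\omega(\varphi)=(e^{2\pi\sqrt{-1}\,\varphi(g_j)})_j\in(\CC^\times)^d$. They are specializations of local systems over the coordinate ring $\mathcal O$ of this torus.

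Deligne's formula \cite[Proposition 2.1.11]{BBD} builds $\IC$ by finitely many direct images and truncations, along a fixed stratification. Carry it out over $\mathcal O$. All complexes that occur are constructible, with finitely generated cohomology stalks. By generic freeness, these stalks become free after inverting one nonzero $p\in\mathcal O$. Each step then commutes with specialization. So the stalk dimensions of our $\IC$ sheaves are constant on $\{p\ne0\}$.

Since the $g_j$ are $\QQ$-independent, the entire function $\varepsilon\mapsto p(\omega(\varepsilon\cdot\mathrm{id}))$ is not identically zero. By Theorem \ref{SVKV} and \eqref{cone}, the constant dimensions are therefore the required ones. Next, $p\circ\omega$ cannot vanish on a nonempty open subset of $\operatorname{Hom}_\QQ(\Gamma,\RR)$. So there is a rational $\varphi$ near the real part map with $p(\omega(\varphi))\ne0$. The zeros of $\varepsilon\mapsto p(\omega(\varepsilon\varphi))$ are isolated, and hence $p(\omega(\varphi/\kappa))\ne0$ for large $\kappa$.
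\end{proof}

Each argument below involves finitely many pairs $(\nu,\beta)$. We choose $\varphi$ and $\kappa$ for them by Lemma \ref{Lrational}, and write $\IC_{\nu,\beta}=\IC_{\nu,\beta}^{\varphi/\kappa}$. The local systems now have finite order. Each is a summand of the direct image of a constant sheaf under a cyclic cover. So $\IC_{\nu,\beta}$ is pure of weight $\height\beta$, and the formalism of weights \cite{Sai} applies. For a finite-dimensional graded space $H^\bullet$ with weight filtration, put
\[
\chi_n(H^\bullet)=\sum_{k,w}(-1)^k\dim\big(\mathrm{gr}^W_wH^k\big)\,v^{\,n-w}.
\]
This is additive in long exact sequences, and $\chi_{n+n'}(H\otimes H')=\chi_n(H)\chi_{n'}(H')$. For example, $\chi_1\big(H_c^\bullet(\CC^\times,\CC[1])\big)=z$.

\subsection{The geometric meaning of $\sR$}

\begin{prop}\label{Pgeom}
For $\gamma\in Q^+$ of height $n$, we have $\sR_{\lambda-\gamma,\lambda}=\chi_n\big(H_c^\bullet(X_\gamma^\times,\IC_{\lambda,\gamma})\big)$.
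\end{prop}

\begin{proof}
Here $\varphi$ and $\kappa$ are chosen for all pairs $(\nu,\beta)$ with $\lambda-\gamma\preceq\nu-\beta\preceq\nu\preceq\lambda$.

\smallskip\noindent\underline{Step 1}. \emph{Purity.}
The left side of \eqref{cone} has weights $\ge n+k$, and the right side has weights $\le n+k$. So both are pure of weight $n+k$. The dual of $\mathcal L$ is its complex conjugate, so the same holds for it, with the same dimensions. By Verdier duality, $H_c^k(X_\gamma,\IC_{\lambda,\gamma})$ is pure of weight $n+k$, and has the dimension of $\mathcal H^{-k}(\IC_{\lambda,\gamma})_0$. Thus
\begin{equation}\label{pure}
\chi_n\big(\mathcal H^\bullet(\IC_{\lambda,\gamma})_0\big)=\sP_{\lambda-\gamma,\lambda},
\qquad
\chi_n\big(H_c^\bullet(X_\gamma,\IC_{\lambda,\gamma})\big)=\overline\sP_{\lambda-\gamma,\lambda}.
\end{equation}

\noindent\underline{Step 2}. \emph{Factorization.}
For $0\preceq\beta\preceq\gamma$, let $Y_\beta\subset X_\gamma$ be the locus where each $y_i$ vanishes at the origin to order exactly $\beta_i$. Let $\Omega\subset X_\beta\times X^\times_{\gamma-\beta}$ consist of the pairs $(y',y'')$ with no common root. Multiplication of polynomials is an \'etale map $\Omega\to X_\gamma$. It identifies $\{0\}\times X^\times_{\gamma-\beta}$ with $Y_\beta$.

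We have $\operatorname{Res}(y_i',y_j'')=\pm\,y_j''(0)^{\beta_i}r_{ij}$, where $r_{ij}=\prod(1-t'/t'')$ runs over the roots $t'$ of $y_i'$ and $t''$ of $y_j''$. Hence, up to a single-valued invertible factor,
\[
\Phi_{\lambda,\gamma}(y'y'')=\Phi_{\lambda,\beta}(y')\ \Phi_{\lambda-\beta,\gamma-\beta}(y'')\ \prod\nolimits_{i,j}r_{ij}^{B_{ij}}.
\]
Each $r_{ij}$ is invertible on $\Omega$ and equals $1$ where $y'=0$. So the last product defines a local system of finite order on all of $\Omega$, which is trivial where $y'=0$. Intermediate extension commutes with \'etale pullback, with external products, and with tensoring by such a local system. Therefore, compatibly with weights,
\[
\IC_{\lambda,\gamma}|_{Y_\beta}\ \cong\ (\IC_{\lambda,\beta})_0\otimes\IC_{\lambda-\beta,\gamma-\beta}|_{X^\times_{\gamma-\beta}}.
\]

\noindent\underline{Step 3}.
Let $\sR'$ be the matrix defined by the right side of the proposition. Summing over the $Y_\beta$ and using \eqref{pure}, we get
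\[
\overline\sP_{\lambda-\gamma,\lambda}=\sum_{0\preceq\beta\preceq\gamma}\sR'_{\lambda-\gamma,\lambda-\beta}\ \sP_{\lambda-\beta,\lambda}.
\]
The same holds for every pair of weights between $\lambda-\gamma$ and $\lambda$. So $\overline\sP=\sR'\sP$ on this interval, and $\sR'=\sR$ there.
\end{proof}

Put $\nu^*=-\nu-2\rho$. The following symmetry is a graded counterpart of Arkhipov--Soergel duality \cite{So}.

\begin{cor}\label{Cinv}
$\sR_{\mu,\lambda}=\sR_{\lambda^*,\mu^*}$ for all $\mu,\lambda\in\h^*$.
\end{cor}

\begin{proof}
We may assume that $\gamma=\lambda-\mu=\mu^*-\lambda^*$ lies in $Q^+$. Inverting all roots is an automorphism of $X_\gamma^\times$. Up to signs, it inverts $y_i(0)$, multiplies $\operatorname{disc}(y_i)$ by $y_i(0)^{2-2\gamma_i}$, and multiplies $\operatorname{Res}(y_i,y_j)$ by $y_i(0)^{-\gamma_j}y_j(0)^{-\gamma_i}$. So in \eqref{master} only the exponents of the $y_i(0)$ change. Modulo integers, the new exponent is the image under $\varphi/\kappa$ of
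\[
(\lambda-\gamma+\alpha_i,\alpha_i)=(\mu+2\rho,\alpha_i)=-(\mu^*,\alpha_i).
\]
Thus inversion takes $\IC_{\lambda,\gamma}$ to $\IC_{\mu^*,\gamma}$ on $X_\gamma^\times$. Apply Proposition \ref{Pgeom} to both.
\end{proof}

\section{Theorems \ref{ThmA} \& \ref{ThmB}: Reflections, vanishing and the recursion}\label{S6}

\subsection{Proof of rule (R2)}
The case $l\notin\ZZ$ is Lemma \ref{Lnonint}. For the other cases, let our matrices act on formal sums of symbols $[\nu]$ by $\mathsf X[\lambda]=\sum_\mu\mathsf X_{\mu,\lambda}[\mu]$.

\smallskip\noindent\underline{Step 1}. \emph{A first relation.}
Let $\lambda\in\Lambda_+$. Lemma \ref{Lint} says that
\[
\sP[\lambda]=\sum_{\nu\in\Lambda_+}\sP_{\nu,\lambda}\big([\nu]-v[s\bullet\nu]\big).
\]
This system is unitriangular. So $[\lambda]-v[s\bullet\lambda]$ is a formal linear combination of the $\sP[\nu]$ with $\nu\in\Lambda_+$ and $\nu\preceq\lambda$. Now apply $\sR$. Each $\sR\sP[\nu]=\overline\sP[\nu]$ is a combination of the elements $[\mu]-v^{-1}[s\bullet\mu]$, $\mu\in\Lambda_+$. Hence so is $\sR\big([\lambda]-v[s\bullet\lambda]\big)$. Comparing coefficients gives
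\begin{align}
\sR_{s\bullet\mu,\lambda}-v\,\sR_{s\bullet\mu,s\bullet\lambda}+v^{-1}\sR_{\mu,\lambda}-\sR_{\mu,s\bullet\lambda}&=0
&&(\lambda,\mu\in\Lambda_+),\label{H1}\\
\sR_{\mu,\lambda}-v\,\sR_{\mu,s\bullet\lambda}&=0
&&(\lambda\in\Lambda_+,\ \mu\in\Lambda_0).\label{H2}
\end{align}

\noindent\underline{Step 2}. \emph{Its mirror image.}
The map $\nu\mapsto\nu^*$ commutes with the dot action. If $\lambda,\mu\in\Lambda_+$, then $s\bullet\mu^*$ and $s\bullet\lambda^*$ also lie in $\Lambda_+$. Substitute them for $\lambda$ and $\mu$ in \eqref{H1}, and apply Corollary \ref{Cinv} to each term. The result is
\[
\sR_{s\bullet\mu,\lambda}-v\,\sR_{\mu,\lambda}+v^{-1}\sR_{s\bullet\mu,s\bullet\lambda}-\sR_{\mu,s\bullet\lambda}=0.
\]
Subtracting this from \eqref{H1} gives $(v+v^{-1})(\sR_{\mu,\lambda}-\sR_{s\bullet\mu,s\bullet\lambda})=0$. So
\[
\sR_{\mu,\lambda}=\sR_{s\bullet\mu,s\bullet\lambda},
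\qquad
\sR_{s\bullet\mu,\lambda}=\sR_{\mu,s\bullet\lambda}+z\,\sR_{\mu,\lambda}
\qquad(\lambda,\mu\in\Lambda_+).
\]
These are the cases $lm>0$ and $l>0>m$ of (R2). The case $l>m=0$ is \eqref{H2}. Finally, let $0=l>m$. Then $\mu^*\in\Lambda_+$ and $\lambda^*\in\Lambda_0$, so
\[
\sR_{\mu,\lambda}=\sR_{\lambda^*,\mu^*}=v\,\sR_{\lambda^*,s\bullet\mu^*}=v\,\sR_{s\bullet\mu,\lambda}.
\]
As $s\bullet\lambda=\lambda$, this is the remaining case. \qed

\subsection{The vanishing theorem behind rule (R3)}

\begin{prop}\label{Pvanish}
Let $\gamma\ne0$ satisfy \eqref{convex}, and let $q_\lambda(\gamma)=0$. Then $\sR_{\lambda-\gamma,\lambda}=zE_\lambda$, where $E_\lambda\in\ZZ_{\ge0}[v]$ and $E_\lambda(1)=N(\gamma)$.
\end{prop}

\begin{proof}
Fix a $\gamma$-generic weight $\lambda'$, which exists by Lemma \ref{Lgeneric}(a). Choose $\varphi$ by Lemma \ref{Lrational}, for the pairs needed in Proposition \ref{Pgeom} for both $\lambda$ and $\lambda'$. Take it so close to the real part map that
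\begin{equation}\label{convexphi}
\varphi\big((\beta,\gamma-\beta)\big)<0\qquad(0\prec\beta\prec\gamma).
\end{equation}
The large integer $\kappa$ will be fixed in Step 2.

\smallskip\noindent\underline{Step 1}. \emph{Removing the scaling action.}
Number the roots $t_1,\ldots,t_n$, and let $i(a)$ be the colour of $t_a$. Then $X_\gamma^\times=(\CC^\times)^n/G$, where $G$ is the group of colour-preserving permutations. In this proof put
\[
B_{ab}=\varphi\big((\alpha_{i(a)},\alpha_{i(b)})\big),\qquad c_a=\varphi\big((\lambda,\alpha_{i(a)})\big).
\]
The pullback of $\mathcal L$ is a $G$-equivariant local system with the monodromy of
\[
\Psi=\prod_{a<b}(t_a-t_b)^{B_{ab}/\kappa}\prod_at_a^{-c_a/\kappa}.
\]
This function is homogeneous of degree $-\varphi(q_\lambda(\gamma))/\kappa=0$. So the local system descends, with its $G$-action, to an open subset of the torus $T=(\CC^\times)^n/\CC^\times$. Let $\mathcal F$ be its intermediate extension to $T$. This is a perverse sheaf, pure of weight $n-1$.

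The quotient map by $G$ is finite. So $H_c^\bullet(X_\gamma^\times,\IC_{\lambda,\gamma})$ is the $G$-invariant part of the compactly supported cohomology of $(\CC^\times)^n$, with coefficients in the pullback of $\mathcal F[1]$. The map $(\CC^\times)^n\to T$ is a $G$-equivariant principal $\CC^\times$-bundle. Its Leray spectral sequence and Proposition \ref{Pgeom} give
\[
\sR_{\lambda-\gamma,\lambda}=zE_\lambda,\qquad E_\lambda=\chi_{n-1}\big(H_c^\bullet(T,\mathcal F)^G\big).
\]
We claim that
\begin{equation}\label{vanish}
H_c^k(T,\mathcal F)=0\qquad\text{for }k\ne0.
\end{equation}
Since $H_c^0(T,\mathcal F)$ has weights $\le n-1$, this will give $E_\lambda\in\ZZ_{\ge0}[v]$. For $k<0$, the claim is Artin's vanishing theorem \cite[\S4.1]{BBD}, because $T$ is affine. Steps 2 and 3 treat $k>0$.

\smallskip\noindent\underline{Step 2}. \emph{The directions of trivial monodromy lie in a pointed cone.}
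The real cocharacter space of $T$ is $\RR^n/\RR(1,\ldots,1)$. On it, define
\[
\psi(u)=\sum_{a<b}B_{ab}\min(u_a,u_b)-\sum_ac_au_a.
\]
This is well defined since $\Psi$ has degree $0$. The exponent of $\Psi$ along the toric divisor of a primitive cocharacter $u$ is $\psi(u)/\kappa$. From $2\min(u_a,u_b)=u_a+u_b-|u_a-u_b|$ we get $\psi=\ell+\theta$, where $\ell$ is linear and
\[
\theta(u)=-\frac12\sum_{a<b}B_{ab}|u_a-u_b|
=-\frac12\int_\RR\varphi\big((\beta_r,\gamma-\beta_r)\big)\,dr,
\qquad\beta_r=\sum_{a:\ u_a>r}\alpha_{i(a)}.
\]
By \eqref{convexphi}, $\theta(u)>0$ for $u\ne0$.

Let $\sigma$ be the convex hull of $\{\psi\le0\}$. The function $\psi$ is linear and rational on each chamber of the arrangement $\{u_a=u_b\}$. So $\sigma$ is a rational polyhedral cone. It contains no line, because $\ell<0$ on $\sigma\setminus\{0\}$. Hence it defines an affine toric variety $U_\sigma\supset T$.

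Choose a smooth complete fan $\Sigma$ which refines the fan of these chambers, and in which $\sigma$ is a union of cones. For this, cut by rational hyperplanes defining $\sigma$ and then take a smooth subdivision. Neither $\sigma$ nor $\Sigma$ depends on $\kappa$. We now require $\kappa>|\psi(u)|$ for every primitive ray generator $u$ of $\Sigma$. Then
\begin{equation}\label{nontriv}
0<\psi(u)/\kappa<1\qquad\text{for every such generator }u\notin\sigma.
\end{equation}

\noindent\underline{Step 3}. \emph{Only an affine chart contributes.}
Let $j:T\to Y$ be the complete toric variety of $\Sigma$. Let $Y'\subset Y$ be the open subvariety given by the cones contained in $\sigma$. We show that the $!$-restriction of $j_!\mathcal F$ to every orbit outside $Y'$ is zero.

Such an orbit belongs to a cone $\tau\not\subset\sigma$, with primitive generators $u^1,\ldots,u^d$. As $\sigma$ is convex, we may assume $u^1\notin\sigma$. The chart of $\tau$ is $\CC^d\times(\CC^\times)^{n-1-d}$, with coordinates $(x,x')$, and the orbit is $\{x=0\}$. Since $\tau$ lies in a closed chamber, we may renumber so that $t_a/t_b$ is regular on the chart for all $a<b$. Each such monomial either vanishes on the orbit or involves $x'$ alone. In the first case, $1-t_a/t_b$ is invertible near the orbit. So near any point of the orbit,
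\[
\Psi=(\text{holomorphic unit})\cdot\prod_{k=1}^dx_k^{\psi(u^k)/\kappa}\cdot\Psi'(x')
\]
for a multivalued function $\Psi'$. Thus $j_!\mathcal F$ is locally an external product. Its first factor is the extension by zero of the local system of $x_1^{\psi(u^1)/\kappa}$ on a punctured disc. By \eqref{nontriv}, this local system is nontrivial. Its $!$- and $*$-extensions therefore agree, and their costalk at the centre is zero. The K\"unneth formula gives the assertion.

It follows that $j_!\mathcal F$ has no cohomology with supports in $Y\setminus Y'$. Also, the toric map $Y'\to U_\sigma$ is proper and is the identity on $T$. Writing $j':T\to U_\sigma$ for the inclusion, we get
\[
H_c^k(T,\mathcal F)=H^k(Y,j_!\mathcal F)=H^k(Y',j_!\mathcal F)=H^k(U_\sigma,j'_!\mathcal F).
\]
The complex $j'_!\mathcal F$ lies in perverse degrees $\le0$, and $U_\sigma$ is affine. By Artin's theorem, the last group vanishes for $k>0$. This proves \eqref{vanish}.

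\smallskip\noindent\underline{Step 4}. \emph{The value at $v=1$.}
Steps 1--3 apply to $\lambda'$ as well, and we take $\kappa$ large enough for both weights. The number $E_\lambda(1)$ is the compactly supported Euler characteristic of the constructible complex $(\pi_*\mathcal F)^G$, where $\pi:T\to T/G$. Since $(\lambda-\lambda',\gamma)=0$, the ratio $\Phi_{\lambda',\gamma}/\Phi_{\lambda,\gamma}$ is a rational power of a scaling-invariant Laurent monomial in the $y_i(0)$. Such a monomial is an invertible function on $T/G$. So replacing $\lambda$ by $\lambda'$ tensors our complex with a rank one local system on all of $T/G$. This does not change the Euler characteristic. Hence $E_\lambda(1)=E_{\lambda'}(1)$.

Put $\mu'=\lambda'-\gamma$. By (R0), $\sP_{\nu,\lambda'}=0$ for $\mu'\prec\nu\prec\lambda'$. So $\overline\sP=\sR\sP$ reads
\[
zE_{\lambda'}=\overline\sP_{\mu',\lambda'}-\sP_{\mu',\lambda'}.
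\]
Thus the polynomial $E_{\lambda'}$ is bar-invariant, hence constant, and $\sP_{\mu',\lambda'}=-vE_{\lambda'}$. By \eqref{char},
\[
E_{\lambda'}=\dim M(\lambda')_{\mu'}-\dim L(\lambda')_{\mu'}.
\]
This equals $N(\gamma)$ by Lemma \ref{Lgeneric}(b).
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[\textbf{Proof of Theorem \ref{ThmA}}]
Only (R3) remains. By Lemma \ref{Lconvex}, its first assertion follows from Proposition \ref{Pvanish}, unless $\gamma=k\alpha_i$ with $i\in\I^0$. In that case $q_\lambda(\gamma)=0$ means $\lambda(\alpha_i^\vee)=0$. For every $\nu\in\lambda-\ZZ\alpha_i$, the element $f_i$ then kills the top of $L(\nu)$. Hence $\sum_j\sP_{\nu-j\alpha_i,\nu}x^j=1-vx$, and
\[
\sum_j\sR_{\lambda-j\alpha_i,\lambda}\,x^j=\frac{1-v^{-1}x}{1-vx}=1+\frac{zx}{1-vx}.
\]
So $E=v^{k-1}$ and $E(1)=1=N(\gamma)$.

Finally, the $(\mu,\lambda)$ entry of $\sR\overline\sR=1$ reads
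\[
z(E-\overline E)+\sum_{\mu\prec\nu\prec\lambda}\sR_{\mu,\nu}\overline\sR_{\nu,\lambda}=0.
\]
As $E\in\ZZ[v]$, this gives $[E]_+=Z$. The value $E(1)=N(\gamma)$ fixes the constant term.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{ThmB}}]
We compute $\sR_{\lambda-\gamma,\lambda}$ for all tame $\lambda$, by induction on $\height\gamma>0$. By (R0), we may assume $q_\lambda(\gamma)=0$. If $\supp\gamma$ is disconnected, apply (R1). If $(\gamma,\alpha_i)>0$ for some $i\in\I^+$, apply (R2). It involves the degree $\gamma-(l-m)\alpha_i$ and, when $l>0>m$, the degree $\gamma+m\alpha_i$. Both have smaller height. The top weights are $\lambda$ and $s\bullet\lambda$, which are tame by Observation \ref{Obs tame}.

Otherwise $\gamma$ is fundamental. It is not a multiple of a $\delta_J$, since then $q_\lambda(\gamma)=0$ would make $\lambda$ critical. So (R3) applies. Only the weights $\nu\uparrow\lambda$ contribute to its sum, and these are tame. The same is true of the sum in \eqref{PfromR}, which now yields $\sP$.

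For arbitrary $\lambda$, this induction stops only when $\gamma\in\NN\delta_J$ and $(\lambda+\rho,\delta_J)=0$. Together with Lemma \ref{L01}, this proves the last assertion of the theorem.

In case (a) there are no critical weights. For (b), note that $(\alpha_i,\delta_J)\le0$ for all $i$. If $\beta$ is a positive imaginary root, then so is $w^{-1}\beta$, and hence $(\beta,w\delta_J)\le0$. An imaginary step therefore adds a nonnegative real number to each $(\nu+\rho,w\delta_J)$. So these numbers never become $0$. Case (c) follows from (b), since $w\delta_J$ is a nonzero element of $Q^+$ supported on $\I^+$.
\end{proof}

\section{Theorem \ref{ThmC}: Necklaces and maximal vectors}\label{S7}

\begin{proof}[\textbf{Proof of Theorem \ref{ThmC}}]
\underline{Step 1}. \emph{Multiplicities and characters.}
A free Lie algebra has no homology in degrees $\ge2$. So $\sP=1-v\mathsf H$ for an integer matrix $\mathsf H$, and
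\[
\sR=(1-v^{-1}\mathsf H)(1-v\mathsf H)^{-1}=1+z\,\mathsf H(1-v\mathsf H)^{-1}.
\]
Put $\mathsf N_{\mu,\lambda}=N(\lambda-\mu)$ if $\mu\prec\lambda$ and $q_\lambda(\lambda-\mu)=0$, and $\mathsf N_{\mu,\lambda}=0$ otherwise. Here every nonzero $\gamma\in Q^+$ is fundamental, and there are no $\delta_J$. By (R0) and (R3), the matrix $(\sR-1)/z$ specializes to $\mathsf N$ at $v=1$. Thus $\mathsf H(1-\mathsf H)^{-1}=\mathsf N$, that is,
\[
\sP(1)^{-1}=1+\mathsf N.
\]
By \eqref{char}, the left side is the matrix of the multiplicities $[M(\lambda):L(\mu)]$. This gives their values in (a). Expanding $\sP(1)=\sum_k(-\mathsf N)^k$ gives (b).

\smallskip\noindent\underline{Step 2}. \emph{Maximal vectors.}
For a subquotient $V$ of $M(\lambda)$, put $h_\mu(V)=\dim(V^{\n^+})_\mu$. Taking invariants is left exact, so a local composition series gives
\begin{equation}\label{hle}
h_\mu(V)\le[V:L(\mu)].
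\end{equation}
For (a), it remains to show that $h_{\lambda-\gamma}(M(\lambda))\ge N(\gamma)$ when $q_\lambda(\gamma)=0$. This is clear if $\gamma\in\NN\alpha_i$ with $i\in\I^0$. Otherwise \eqref{convex} holds, and Lemma \ref{Lgeneric} gives the inequality on a dense subset of the hyperplane. The maximal vectors form the kernel of a matrix depending polynomially on $\lambda$. So the inequality holds on the whole hyperplane.

\smallskip\noindent\underline{Step 3}. \emph{Submodules and quotients.}
Let $K\subseteq M(\lambda)$ be a submodule, and let $V=M(\lambda)/K$. By (a), left exactness and \eqref{hle},
\[
[M(\lambda):L(\mu)]=h_\mu(M(\lambda))\le h_\mu(K)+h_\mu(V)\le[K:L(\mu)]+[V:L(\mu)].
\]
The two ends are equal. So \eqref{hle} is an equality for both $K$ and $V$, which gives the formula for $\ch V$. Let $K'\subseteq K$ be generated by the maximal vectors of $K$. Then $[K':L(\mu)]\ge h_\mu(K)=[K:L(\mu)]$ for all $\mu$. Hence $K'=K$, which proves (c).
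\end{proof}

\end{document}
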